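# Brascamp–Lieb inequalities on step-two groups and for curved polynomial maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all Brascamp–Lieb inequalities, global or local and including endpoints, for projections of a step-two nilpotent group along arbitrary homogeneous subgroups. We also find the best constant up to a factor depending only on the dimension and the sum of the exponents. This follows from a curvature-weighted inequality for arbitrary polynomial maps. The same method determines all Loomis–Whitney inequalities in Carnot groups of every step.

## 1. Introduction

Given maps $\pi_j:\mathbb R^n\to\mathbb R^{n_j}$ and exponents $c_1,\dots,c_m\ge0$, we ask when

$$\int\prod_j f_j(\pi_jx)^{c_j}\,dx\le \mathrm{BL}\prod_j\Big(\int f_j\Big)^{c_j}\qquad\text{for all } f_j\ge0. \tag{1}$$

Here $\mathrm{BL}$ denotes the best constant. We write $|c|=\sum c_j$.

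### Previous results

For linear maps, Lieb [Li] computed $\mathrm{BL}$, and Bennett, Carbery, Christ and Tao [BCCT] characterized its finiteness. The nonlinear versions in [BBBCF, Du] apply when the linearized inequality holds, so they do not detect curvature.

Fässler, Orponen and Pinamonti [FOP] proved a Loomis–Whitney inequality in $\mathbb H^1$ that holds only because of curvature. It was extended to $\mathbb H^n$ [FP], to corank-one groups [ZY] and to Reiter–Heisenberg groups [RH].

Huang and Stovall [HS] studied a class of projections of $\mathbb H^n$ with higher-dimensional fibres; see also [Fi]. They found necessary conditions and stronger sufficient conditions. They asked for the sharp ones, and raised the problem for general projections, other nilpotent groups and local inequalities.

For one-dimensional fibres, the local problem is solved up to endpoints [TW, St], and bilinear polynomial endpoints are treated in [CDSS]. Tao and Wright [TW] pointed out the difficulty of higher-dimensional fibres. For those, Gressman treated certain quadratic models [Gr1] and proved a testing criterion on a particular scaling line [Gr2]. I have not been able to consult the related recent preprint [PS].

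### New results

A **datum** $\mathbf D$ consists of Euclidean spaces $V,Z$, an alternating bilinear map $\beta:V\times V\to Z$, and linear surjections $p_j:V\to V_j'$ and $q_j:Z\to Z_j'$ onto Euclidean spaces. Their kernels $V_j,Z_j$ must satisfy $\beta(V_j,V_j)\subset Z_j$.

The datum defines the group $G=V\times Z$ with product
$$(v,z)(v',z')=(v+v',\,z+z'+\tfrac12\beta(v,v')),$$
and the subgroups $H_j=V_j\times Z_j$. Every family of homogeneous subgroups of a step-two Carnot group arises in this way. In coordinates, the projection $G\to G/H_j$ is

$$\pi_j(v,z)=\big(p_jv,\ q_j(z-\tfrac12\beta(v^\perp,v))\big),$$

where $v^\perp$ is the component of $v$ orthogonal to $V_j$. Put $Q=\dim V+2\dim Z$ and $Q_j=\dim V_j'+2\dim Z_j'$.

For positive semidefinite operators $S,S'$ on $V$, put $[S,S']=\beta(S\otimes S')\beta^*$. This operator on $Z$ is symmetric, bilinear and monotone in $S,S'$. Define

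$$\mathcal K(\mathbf D)^2=\sup_{\substack{S,L>0\\ [S,S]\le L}}\ \frac{\det S\,\det L}{\prod_j\big(\det(p_jSp_j^*)\det(q_jLq_j^*)\big)^{c_j}}. \tag{2}$$

Let $\mathcal K_R$ be defined in the same way with the additional constraints $S,L\le R$.

A **weighting** $w$ is a choice of bases $(v_a)$ of $V$ and $(z_e)$ of $Z$, with a real weight for each basis vector. It is **admissible** if $w(v_a)+w(v_b)\le w(z_e)$ whenever $\beta(v_a,v_b)$ has a nonzero $z_e$-coefficient. Let $\deg w$ be the sum of all weights. Let $\deg_jw$ be the largest total weight of a set of basis vectors that $p_j\oplus q_j$ maps bijectively to a basis of $V_j'\oplus Z_j'$.

**Theorem 1.** For every datum,
$$C^{-1-|c|}\,\mathcal K(\mathbf D)\le \mathrm{BL}\le C^{1+|c|}\,\mathcal K(\mathbf D),$$
where $C$ depends only on $\dim G$. The constant is finite if and only if

$$\deg w\le\sum_jc_j\deg_jw \tag{3}$$

for every admissible $w$. Inequality (1) holds with integration restricted to a bounded neighbourhood of the identity if and only if (3) holds for every admissible $w\le0$. Both sets of exponents are closed rational polyhedra.

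In the Heisenberg group the criterion is a condition on subspaces. Put $\varphi(U)=\dim U-\sum c_j\dim p_jU$.

**Corollary 2.** For arbitrary homogeneous subgroups of $\mathbb H^n$, the constant in (1) is finite if and only if $Q=\sum c_jQ_j$ and
$$\varphi(U)+\varphi(U')\le\varphi(V)\qquad\text{whenever } U\subset U'\subset V \text{ and } \beta(U,U')=0.$$
In particular, the necessary conditions of [HS, Theorem 1.1] are sufficient.

Theorem 1 also covers the form $\int f(x,t)\,g(y,t+b(x,y))\,dx\,dy\,dt$ for every vector-valued bilinear map $b$. To see this, take $\beta((x,y),(x',y'))=b(x,y')-b(x',y)$. When $b$ is symmetric, shears in $t$ turn this form into convolution with the surface $(u,-\frac12b(u,u))$. Thus Theorem 1 gives the exact $L^p$-improving range for every quadratic surface, in every dimension and codimension.

We next allow variable coefficients. Let the maps $\pi_j$ and a matrix $\theta(x)$ be polynomial on $\mathbb R^n$, of degree at most $d$, and put $V(x)=\ker\theta(x)$. Let $\Omega$ be an open set on which the $\pi_j$ are submersions, $\theta$ has full row rank, and each $V_j'(x)=d\pi_jV(x)$ has constant dimension.

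The **osculating datum** $\mathbf D(x)$ has $Z=\mathbb R^n/V$ and $Z_j'=\mathbb R^{n_j}/V_j'$. The maps $p_j,q_j$ are induced by $d\pi_j(x)$, and $\beta$ is the Lie bracket of sections of $V$, taken modulo $V$. The condition $\beta(V_j,V_j)\subset Z_j$ holds because $\ker d\pi_j$ is involutive.

**Theorem 3.** (a) With $C=C(n,d)$,
$$\int_\Omega\mathcal K(\mathbf D(x))^{-1}\prod_jf_j(\pi_jx)^{c_j}\,dx\le C^{1+|c|}\prod_j\Big(\int f_j\Big)^{c_j}.$$
(b) Suppose $x_0\in\Omega$ and $Q=\sum c_jQ_j$. Then (1) holds on some neighbourhood of $x_0$ if and only if $\mathbf D(x_0)$ satisfies (3) for every admissible $w$.

When $Z=0$, part (a) is the polynomial case of Duncan's inequality [Du].

For one-dimensional fibres we can treat every step. Let $G$ be a Carnot group of homogeneous dimension $Q\ge2$, and let $X_1,\dots,X_m$ be nonzero vectors spanning its first layer. For a basis of the Lie algebra consisting of iterated brackets of the $X_j$, let $b_j$ count all occurrences of $X_j$. Let $\mathcal P$ be the convex hull of these vectors $b$.

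**Theorem 4.** For the projections $\pi_j:G\to G/\exp(\mathbb RX_j)$, the constant in (1) is finite if and only if $(Q-1)c\in\mathcal P$.

This is the polytope suggested by [TW, St]. The point of Theorem 4 is the multilinear strong-type endpoint. We do not settle the case of higher-dimensional subgroups in step three and above.

### Method

Section 2 uses Guth's polynomial method [Gu, ZR] to replace the functions by ellipsoids at a single point. Combining that method with an estimate along fibres is an idea of Gressman [Gr1].

The resulting ellipsoids need not satisfy $[S,S]\le L$. We control only brackets with vectors in a fibre, and only modulo that fibre. The central step, Proposition 7, converts this partial information into the full constraint at bounded cost.

**Conventions.** Implicit constants depend only on $n$ and $d$ unless stated otherwise. We discard factors with $c_j=0$ or $n_j=0$. We identify an operator $S\ge0$ with the ellipsoid $S^{1/2}(\text{unit ball})$. The kernel of a linear surjection $P$ carries the measure for which Fubini's formula holds. For a symmetric convex body $B$ we then have

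$$|B|\approx|B\cap\ker P|\,|PB|. \tag{4}$$

It suffices to prove our inequalities for $f_j\in C_c$, by monotone convergence and majorization by lower semicontinuous functions.

## 2. Reduction to one point

Let $T^1,\dots,T^s$, with $s\le n$, be kernels of polynomial matrices. Assume that each satisfies on $\Omega$ the hypotheses imposed on $V$ before Theorem 3.

**Proposition 5.** Let $K\subset\Omega\cap B(0,\rho)$ be compact. Let $f_0,f_1,\dots,f_m$ be bounded, compactly supported, upper semicontinuous probability densities on $\mathbb R^n,\mathbb R^{n_1},\dots,\mathbb R^{n_m}$. Suppose that $f_0=0$ off $K$, and that $f_j\circ\pi_j>0$ wherever $f_0>0$. Then there exist:

- a point $x$ with $f_0(x)>0$;
- centred ellipsoids $\Lambda\subset \overline{B(0,\rho)}$ and $E_j\supset d\pi_j(x)\Lambda$;
- symmetric convex bodies $\mathcal A_j$ in $\ker d\pi_j(x)$, contained in $\Lambda$;
- numbers $u_0,\dots,u_m\ge1$ with $u_0\prod_{j\ge1}u_j^{c_j}\le C^{1+|c|}$.

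Writing $f_0=f_0(x)$ and $f_j=f_j(\pi_jx)$, they satisfy

$$\frac1{u_0f_0}\le|\Lambda|\lesssim\frac1{f_0},\qquad |E_j|\le\frac{u_j}{f_j},\qquad|\mathcal A_j|\ge\frac{f_j}{u_jf_0}. \tag{5}$$

Moreover, if $a$ is a local section of $\ker d\pi_j$ and $b$ is a local section of $T^i$, then at $x$

$$a\in\mathcal A_j,\ \ d\pi_jb\in E_j\quad\Longrightarrow\quad d\pi_j[a,b]\in E_j+d\pi_jT^i. \tag{6}$$

We use Guth's visibility theorem [Gu] in the form given in [ZK, Theorem 2.1].

> Let $R>1$, and let $M$ be a probability distribution on the unit lattice cubes $\kappa$ within distance $R$ of $0\in\mathbb R^N$. There is a probability measure $\mu$ on nonzero polynomials of degree at most $D\lesssim_N R$ such that, for each such cube,
> $$v\mapsto\int\!\!\int_{\{p=0\}\cap\kappa}|v\cdot \mathbf n_p|\,d\mathcal H^{N-1}\,d\mu(p)$$
> is a norm whose unit ball has volume $\lesssim_N (R^NM(\kappa))^{-1}$. Here $\mathbf n_p$ is the unit normal.

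Let $f$ be one of our densities, defined on $\mathbb R^N$. By upper semicontinuity, a sufficiently fine grid of side $\delta$ satisfies $\sum_\kappa\delta^N\sup_\kappa f\le2$. Apply the theorem on this grid, with $M(\kappa)$ proportional to $\sup_\kappa f$. With $\phi$ the uniform probability density on $[-\delta,\delta]^N$, set

$$\mathsf N(y,v)=\frac1D\int\!\!\int_{\{p=0\}}\phi(y-z)\,|v\cdot\mathbf n_p(z)|\,d\mathcal H^{N-1}(z)\,d\mu(p).$$

Where $f(y)>0$ this is a norm. Rescaling the volume bound gives

$$|\{v:\mathsf N(y,v)\le1\}|\lesssim\frac{(D\delta)^N}{R^NM(\kappa)}\lesssim\frac1{f(y)}\qquad(y\in\kappa). \tag{7}$$

Let $\mathsf N_j$ be the field obtained from $f_j$, and put $\pi_0=\mathrm{id}$.

**Lemma 6.** Let $\Sigma$ be a Borel subset of $\Omega$, or of a fibre of some $\pi_i$ in $\Omega$. Let $k$ be the dimension of that manifold and $T_x\Sigma$ its tangent space. Let $g_l$ be $O(1)$ rational functions of degree $O(1)$, with nonvanishing denominators and $|g_l|\le1$ on $\Sigma$. For any $j$, put
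$$B(x)=\Big\{v\in T_x\Sigma:\ \mathsf N_0(x,v)+\mathsf N_j(\pi_jx,d\pi_jv)+\sum_l|dg_l(v)|\le1\Big\}.$$
Then $\int_\Sigma\mathcal H^k(B(x))^{-1}\,d\mathcal H^k(x)\lesssim1$.

*Proof.* Consider a seminorm $\int|\xi(v)|\,d\nu(\xi)$ on a $k$-dimensional space. Its unit ball $B$ satisfies
$$|B|^{-1}\lesssim\int|\xi_1\wedge\dots\wedge\xi_k|\,d\nu^k.$$
Indeed, this is trivial if the seminorm is degenerate. Otherwise, by John's theorem and linear invariance, we may assume it is comparable to $|v|$. Then $\int\operatorname{dist}(\xi,W)\,d\nu\gtrsim1$ for every proper subspace $W$, and we integrate one variable at a time.

Apply this to $B(x)$ and expand into $O(1)$ terms. Fix a term with $h$ hypersurface factors, and fix their polynomials $P_1,\dots,P_h$, which we may take square-free. Let $\psi_i\in\{\pi_0,\pi_j\}$, $\phi_i$ and $D_i$ be the corresponding maps, densities and degree bounds. Let $g$ list the other $k-h$ functions in the term. The wedge product is the Jacobian of
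$$\Sigma\times\prod_i\{P_i=0\}\ni(x,z_1,\dots,z_h)\longmapsto\big(\psi_1(x)-z_1,\dots,\psi_h(x)-z_h,\ g(x)\big).$$

We may ignore the null sets where $\nabla P_i(z_i)=0$. A preimage of $(y_1,\dots,y_h,t)$ with nonzero Jacobian is then determined by a nondegenerate solution $x$ of $n$ polynomial equations. These are the fibre equations, $P_i(\psi_i(x)-y_i)=0$, and $g(x)=t$ with denominators cleared. By Bézout's theorem there are $O(D_1\cdots D_h)$ such solutions.

Now apply the area formula with the weight $\prod_i D_i^{-1}\phi_i(y_i)$. Since $t\in[-1,1]^{k-h}$, the integral is $O(1)$. Averaging over the polynomials completes the proof. ∎

*Proof of Proposition 5.* Work on $\{f_0>0\}$. Let $\Lambda(x)$ be the John ellipsoid of $\{v:\mathsf N_0(x,v)+\|v\|_1/\rho\le1\}$, and let $E_j^0(y)$ be that of $\{\mathsf N_j(y,\cdot)\le1\}$. These depend measurably on the point.

Fix $j$ and $y$. Let $M_y$ be the positive matrix taking $E_j^0(y)$ to the unit ball. For $x\in\Omega$, let $\Gamma^i_y(x)$ be the orthogonal projection onto $M_y\,d\pi_j(x)T^i(x)$.

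The entries of $\Gamma^i_y$ are bounded by $1$, and are rational in $x$ of degree $O(1)$, independently of $M_y$. To check the degree, write the subspace as the range of a positive semidefinite polynomial matrix $H(x)$ of degree $O(1)$ and constant rank $r$. With $\chi(t)=t^{r-n_j}\det(t-H)$, the projection is $1-\chi(H)/\chi(0)$.

Differentiating with $y$ fixed and then setting $y=\pi_jx$, define
$$\mathcal A_j(x)=\{a\in\Lambda(x)\cap\ker d\pi_j(x):\ \|\partial_a\Gamma_y^i(x)\|\le1\text{ for all }i\},$$
$$U_0=\frac1{f_0|\Lambda|},\qquad U_j=\frac1{f_0\,|\Lambda\cap d\pi_j^{-1}E_j^0|}+\frac{f_j\circ\pi_j}{f_0\,|\mathcal A_j|}.$$

We claim that $\int U_jf_0\lesssim1$ for $0\le j\le m$. For $U_0$ and the first term of $U_j$, use Lemma 6 with $k=n$ and $g_l=x_l/\rho$. For the second term, the coarea formula gives
$$\int f_j(y)\int_{\pi_j^{-1}(y)\cap\{f_0>0\}}\mathcal H^k(\mathcal A_j(x))^{-1}\,d\mathcal H^k(x)\,dy,\qquad k=n-n_j.$$
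Lemma 6 bounds the inner integral once we add the entries of the $\Gamma_y^i$ to the list $g_l$.

Hence some $x$ satisfies $U_0+\sum c_jU_j\lesssim1+|c|$. A symmetric convex body $\Lambda'\subset\Lambda$ satisfies $\Lambda\subset C(|\Lambda|/|\Lambda'|)\Lambda'$. By (7), the ellipsoid $E_j=C(1+U_j)E_j^0$ therefore contains $d\pi_j\Lambda$. Take $u_0=1+U_0$ and $u_j=C'(1+U_j)^n$. This gives (5), and the weighted arithmetic–geometric mean inequality bounds $u_0\prod u_j^{c_j}$.

For (6), put $e=M_y\,d\pi_jb$. Differentiating $\Gamma_y^ie=e$ gives
$$(1-\Gamma_y^i)\,\partial_ae=(\partial_a\Gamma_y^i)\,e.$$
Since $d\pi_ja\equiv0$, we have $\partial_ae=M_y\,d\pi_j[a,b]$. This vector is therefore within distance $|e|$ of $M_y\,d\pi_jT^i$, which proves (6). ∎

## 3. The matrix inequality

Fix a datum. Write $\ell=\log\det$, $\ell_j(L)=\ell(q_jLq_j^*)$ and $\sigma=|c|-1$, and put
$$\Phi_V(S)=\ell(S)-\sum c_j\ell(p_jSp_j^*),\qquad\Phi_Z(L)=\ell(L)-\sum c_j\ell_j(L).$$

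Operators on $V_j$ are extended by zero to $V$, but their determinants are computed on $V_j$. If $\iota_j:V_j\to V$ is the inclusion, the section of the ellipsoid $S$ by $V_j$ is $S_{(j)}=(\iota_j^*S^{-1}\iota_j)^{-1}$. A positive operator $A$ on $V_j$ satisfies $A\le S$ if and only if $A\le S_{(j)}$.

In this section, $O(1)$ denotes a quantity bounded by $C(1+|c|)$, where $C$ depends only on $\dim V+\dim Z$.

**Proposition 7.** Let $S,L,A_j$ be positive definite on $V,Z,V_j$ respectively, with $A_j\le S$. Put
$$\xi_j=\ell(S_{(j)})-\ell(A_j),\qquad\eta_j=\ell_j(L+[A_j,S])-\ell_j(L).$$
There are $0<B\le S$ and $0<F\le2(L+[S,S])$ such that $[B,B]\le F$ and
$$\Phi_V(B)+\Phi_Z(F)\ge\Phi_V(S)+\Phi_Z(L)-\frac12\sum c_j(\xi_j+\eta_j)-O(1).$$

Changing coordinates in $V_j'$ and $Z_j'$ alters both sides equally, so assume $p_jp_j^*=1$ and $q_jq_j^*=1$. The Schur complement formula then gives

$$\Phi_V(S)=\sum c_j\ell(S_{(j)})-\sigma\ell(S). \tag{8}$$

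It also shows that $\ell-\ell_j$ is increasing, since it is the log-determinant of a section.

We use the geometric mean $X\#Y=X^{1/2}(X^{-1/2}YX^{-1/2})^{1/2}X^{1/2}$, extended to semidefinite operators by decreasing limits. It is symmetric and monotone. It also satisfies (see [An])
$$P(X\#Y)P^*\le(PXP^*)\#(PYP^*),\qquad(X\#Y)\otimes(X'\#Y')=(X\otimes X')\#(Y\otimes Y'),$$
and $\ell(X\#Y)=\frac12(\ell(X)+\ell(Y))$. Consequently,

$$[X\#Y,X'\#Y']\le[X,X']\#[Y,Y'],\qquad\ell_j(X\#Y)\le\tfrac12(\ell_j(X)+\ell_j(Y)). \tag{9}$$

**Lemma 8.** Given $S,A_j$ as above and $0<\varepsilon\le1$, there are $0<S'\le S$ and positive definite $A_j'$ on $V_j$, with $A_j'\le A_j$ and $A_j'\le S'$, such that
$$\sigma S'\le\sum c_jA_j'+\varepsilon S,\qquad\sum c_j\ell(A_j')-\sigma\ell(S')\ge\sum c_j\ell(A_j)-\sigma\ell(S)-O(1).$$

*Proof.* Maximize
$$\sigma\ell(W)-\sum c_j\ell(A_j^{-1}+\iota_j^*W\iota_j)-\varepsilon\operatorname{tr}(SW)\qquad\text{over }W\ge S^{-1}.$$
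The trace term ensures that a maximizer exists. At a maximizer, put $S'=W^{-1}$ and $A_j'=(A_j^{-1}+\iota_j^*W\iota_j)^{-1}$. The derivative in every positive semidefinite direction is nonpositive, which gives the first inequality. For the second, compare with $W=S^{-1}$ and use $\iota_j^*S^{-1}\iota_j\le A_j^{-1}$. ∎

**Lemma 9.** Suppose that operators on $Z$ satisfy $L>0$, $Y\ge0$, $0\le X_j\le X$ and $\sigma X\le\sum c_jX_j+Y$. Then
$$\Phi_Z(L)-\Phi_Z(L+X)\le\sum c_j\big(\ell_j(L+X_j)-\ell_j(L)\big)+\operatorname{tr}(L^{-1}Y).$$

*Proof.* Put $H=\int_0^1(L+tX)^{-1}dt\le L^{-1}$. Then $\ell(L+X)-\ell(L)=\operatorname{tr}(HX)$, while
$$\ell(L+X_j)-\ell(L)=\int_0^1\operatorname{tr}\big((L+tX_j)^{-1}X_j\big)\,dt\ge\operatorname{tr}(HX_j).$$
Since $\ell-\ell_j$ is increasing,
$$\sum c_j\big(\ell_j(L+X)-\ell_j(L+X_j)\big)\le\sum c_j\operatorname{tr}\big(H(X-X_j)\big)\le\operatorname{tr}(HX)+\operatorname{tr}(HY).$$
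Rearranging proves the lemma. ∎

*Proof of Proposition 7.* Choose $\varepsilon\in(0,1]$ with $\varepsilon\operatorname{tr}(L^{-1}[S,S])\le1$.

**Step 1: construction of $B$.** Apply Lemma 8 to $(S,A_j)$, obtaining $(S',A_j')$. Apply it again to $(S'\#S,\ A_j'\#S_{(j)})$, and call the result $(B,M_j)$. Then $B\le S$ and

$$\sigma S'\le\sum c_jA_j'+\varepsilon S,\qquad\sigma B\le\sum c_jM_j+\varepsilon S. \tag{10}$$

Since $M_j\le B_{(j)}$, formula (8) and Lemma 8 give

$$\begin{aligned}\Phi_V(B)&\ge\tfrac12\Big(\sum c_j\ell(A_j')-\sigma\ell(S')\Big)+\tfrac12\Phi_V(S)-O(1)\\&\ge\Phi_V(S)-\tfrac12\sum c_j\xi_j-O(1).\end{aligned} \tag{11}$$

**Step 2: construction of $F$.** Put
$$L_1=L+[S',S],\qquad L_*=L\#L_1,\qquad F=L_*+[B,B],\qquad P_j=(L+[A_j,S])\#L_1.$$
By (9), $[B,B]\le[S'\#S,S\#S']\le[S',S]$. Thus $L\le L_*\le F\le2L_1$. We also have

$$L_*\le P_j,\qquad[A_j',S]\le P_j,\qquad[M_j,B]\le P_j. \tag{12}$$

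The first inequality is monotonicity. The second holds because $[A_j',S]$ lies below both factors of $P_j$. For the third, (9) gives
$$[M_j,B]\le[A_j'\#S_{(j)},\,S\#S']\le[A_j',S]\#[S_{(j)},S']\le P_j.$$

**Step 3: two applications of Lemma 9.** First take base $F$, with $X=[S',S]$ and $X_j=[A_j',S]$. By (10), we may take $Y=\varepsilon[S,S]$. Since $L_1\le F+X\le3L_1$, we obtain

$$\Phi_Z(F)-\Phi_Z(L_1)\le\sum c_j\big(\ell_j(F+[A_j',S])-\ell_j(F)\big)+O(1). \tag{13}$$

Next take base $L_*$ and $X=[B,B]$. List each map $q_j$ twice, with exponent $c_j/2$; this changes neither $\Phi_Z$ nor $\sigma$. Assign to the two copies
$$X_j^+=2[M_j,B]-[M_j,M_j]=X-[B-M_j,B-M_j],\qquad X_j^-=[M_j,M_j].$$
Both lie between $0$ and $X$, and their average is $[M_j,B]$. So (10) again supplies the hypothesis of Lemma 9, with the same $Y$.

The subgroup condition $\beta(V_j,V_j)\subset Z_j$ gives $q_jX_j^-q_j^*=0$. The second copies therefore contribute nothing, and we gain a factor of two:

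$$2\big(\Phi_Z(L_*)-\Phi_Z(F)\big)\le\sum c_j\big(\ell_j(L_*+[M_j,B])-\ell_j(L_*)\big)+O(1). \tag{14}$$

Here we used $L_*+X_j^+\le2(L_*+[M_j,B])$. This step is modelled on the Faltings–Wüstholz theorem on tensor products of semistable filtered spaces.

**Step 4: summation.** For $X\ge0$, the increment $\ell_j(P+X)-\ell_j(P)$ decreases as $P$ increases, by the integral formula in Lemma 9. We may therefore replace $F$ on the right of (13) by the smaller operator $L_*+[M_j,B]$. After adding (14), the right sides telescope. By (12) and (9),

$$\begin{aligned}2\Phi_Z(L_*)-\Phi_Z(F)-\Phi_Z(L_1)&\le\sum c_j\big(\ell_j(P_j)-\ell_j(L_*)\big)+O(1)\\&\le\tfrac12\sum c_j\eta_j+\gamma+O(1),\end{aligned}$$

where
$$\gamma=\sum c_j\Big(\tfrac12\ell_j(L)+\tfrac12\ell_j(L_1)-\ell_j(L_*)\Big)=\Phi_Z(L_*)-\tfrac12\Phi_Z(L)-\tfrac12\Phi_Z(L_1).$$
The left side equals $2\gamma+\Phi_Z(L)-\Phi_Z(F)$, and $\gamma\ge0$ by (9). Hence
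$$\Phi_Z(F)\ge\Phi_Z(L)-\tfrac12\sum c_j\eta_j-O(1).$$
Adding (11) completes the proof. ∎

## 4. The weighted inequality

*Proof of Theorem 3(a).* Fix a compact set $K\subset\Omega\cap B(0,\rho)$. For $R$ sufficiently large in terms of $\rho$ and $\sup_K\|\beta\|$, we prove the stronger estimate

$$I:=\int_K\mathcal K_R(\mathbf D(x))^{-1}\prod f_j(\pi_jx)^{c_j}\,dx\le C^{1+|c|} \tag{15}$$

for probability densities $f_j\in C_c$. Since $\mathcal K_R\le\mathcal K$, exhausting $\Omega$ then gives part (a).

The supremum defining $\mathcal K_R$ is unchanged if we require $[S,S]<L$. Hence $\mathcal K_R(\mathbf D(x))$ is positive and lower semicontinuous. Assume $I>0$, and let $f_0$ be the integrand of (15), extended by zero and divided by $I$. Apply Proposition 5 with the single distribution $V$.

At the resulting point, let $S$ represent $\Lambda\cap V$, let $L$ represent the image of $\Lambda$ in $Z$, and let $A_j$ represent the John ellipsoid of $\mathcal A_j\cap V_j$. Put $C_j=q_j(L+[A_j,S])q_j^*$. Below, bars denote volumes of the corresponding ellipsoids.

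The operator $[A_j,S]$ equals $\sum\beta(a,b)\beta(a,b)^*$, where $a,b$ run over the principal semiaxes of $A_j,S$. By (6) and $d\pi_j\Lambda\subset E_j$, the ellipsoid $C_j$ lies in a bounded dilate of the image of $E_j$ in $Z_j'$. So (4) gives
$$|S||L|\approx|\Lambda|,\qquad|p_jS||C_j|\lesssim|E_j|,\qquad|A_j||L\cap Z_j|\gtrsim|\mathcal A_j|.$$

The pair $(B,F)$ from Proposition 7 is allowed in the definition of $\mathcal K_R$. Therefore, suppressing factors $C^{1+|c|}$ and using (4) and (5),

$$\begin{aligned}\mathcal K_R&\gtrsim|S||L|\prod_j\left(\frac1{|p_jS|^2|q_jL|^2}\cdot\frac{|A_j|}{|S\cap V_j|}\cdot\frac{|q_jL|}{|C_j|}\right)^{c_j/2}\\&\gtrsim|\Lambda|\prod_j\left(\frac{|\mathcal A_j|}{|\Lambda||E_j|}\right)^{c_j/2}\gtrsim\frac1{u_0f_0}\prod_j\Big(\frac{f_j}{u_j}\Big)^{c_j}.\end{aligned}$$

By the definition of $f_0$, we have $I=\prod f_j^{c_j}/(\mathcal K_Rf_0)$. The bound on $u_0\prod u_j^{c_j}$ now proves (15). ∎

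## 5. Finiteness and sharpness

**Lemma 10.** The quantity $\mathcal K$ is finite if and only if (3) holds for all admissible $w$. In that case $\mathcal K$ is bounded on nearby data. For any $R>0$, $\mathcal K_R$ is finite if and only if (3) holds for all admissible $w\le0$.

*Proof.* Write $\Delta(w)=\deg w-\sum c_j\deg_jw$. Given an admissible $w$ and $t>0$, put
$$S=\lambda\sum e^{2tw(v_a)}v_av_a^*,\qquad L=\lambda\sum e^{2tw(z_e)}z_ez_e^*.$$
For a small $\lambda>0$ independent of $t$, we have $[S,S]\le L$. If $w\le0$, we can also ensure $S,L\le R$. By the Cauchy–Binet formula, the logarithm of the quotient in (2) differs from $2t\Delta(w)$ by a quantity bounded in $t$. Letting $t\to\infty$ proves necessity.

For the converse we use compactness, as in [BBFL]. Suppose that $\mathbf D_k\to\mathbf D$ and that the quotient in (2) tends to infinity along allowed pairs $(S_k,L_k)$. Pass to a subsequence along which orthonormal eigenbases converge. Give the limiting bases the weights $w_k$ equal to half the logarithms of the eigenvalues.

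Any coefficient of $\beta$, or minor of $p_j$ or $q_j$, that is nonzero in the limiting bases stays bounded away from zero for large $k$. It follows that $w_k$ satisfies the admissibility inequalities for $\mathbf D$ up to a bounded error. By Cauchy–Binet, the logarithm of the quotient is at most $2\Delta(w_k)$ plus a bounded error.

A point that satisfies the defining inequalities of a polyhedral cone up to bounded error lies within bounded distance of the cone (Hoffman's bound). Since $\Delta$ is Lipschitz and nonpositive on the admissible cone, we have a contradiction. For $\mathcal K_R$, include the inequalities $w\le0$ in the definition of the cone. ∎

*Proof of Theorem 1.* Apply Theorem 3(a) with $\theta=dz-\frac12\beta(v,dv)$ and $\Omega=G$. The osculating datum at the identity is $\mathbf D$. Left translations preserve the distribution and the measures on $G$ and $G/H_j$. Thus $\mathcal K(\mathbf D(x))=\mathcal K(\mathbf D)$ for every $x$, which gives the upper bound. Likewise, $\mathcal K_R(\mathbf D(x))\le\mathcal K_{R'}(\mathbf D)$ on a compact set, for some $R'$. So (15) gives the local upper bound.

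For the lower bounds, suppose $[S,S]\le L$, and let $W\subset G$ be the product of these two ellipsoids. If $v,v_0$ lie in the ellipsoid $S$, then $\beta(v_0,v)$ lies in the ellipsoid $L$. If also $p_jv=p_jv_0$, then
$$q_j\beta(v^\perp,v)-q_j\beta(v_0^\perp,v_0)=q_j\beta(v_0,v).$$
Each vertical slice of $\pi_jW$ therefore lies in a translate of the ellipsoid $\frac32q_jL$, and so $|\pi_jW|\lesssim|p_jS||q_jL|$. Testing (1) on $f_j=1_{\pi_jW}$ gives the lower bound. If $S,L\le R$ with $R$ small, then $W$ lies in any prescribed neighbourhood of the identity. Hence the local inequality forces $\mathcal K_R<\infty$.

Lemma 10 now gives both criteria. They depend on the bases only through the vanishing pattern of finitely many coefficients and minors. For each pattern, subdivide the cone of weights into rational cones on which all $\deg_j$ are linear. This yields finitely many rational linear inequalities in $c$. ∎

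*Proof of Theorem 3(b).* Sufficiency follows from part (a) and the local boundedness in Lemma 10.

For necessity, translate so that $x_0=0$ and $\pi_j(0)=0$. Split the source as $V\times Z$ and the targets as $V_j'\times Z_j'$. Conjugate the maps by the dilations $(v,z)\mapsto(rv,r^2z)$. The scaling hypothesis leaves the constant in (1) unchanged. As $r\to0$, the maps converge in $C^1_{\rm loc}$ to
$$\pi_j^0(v,z)=(p_jv,\ q_jz+h_j(v)),$$
with $h_j$ quadratic. By Fatou's lemma, these limits satisfy (1) globally.

The rescaled distributions converge to $dz=\zeta(v,dv)$, where $\zeta$ is bilinear and $\zeta(a,b)-\zeta(b,a)=\beta(a,b)$. In the coordinate $z-\frac12\zeta(v,v)$, this is the horizontal distribution of $G$, and the maps $\pi_j^0$ keep their form.

By semicontinuity of rank, the horizontal vectors killed by $d\pi_j^0$ form a space of dimension at least $\dim V_j$. Their $V$-components lie in $V_j$, so they are exactly the left translates of $V_j$. Hence $\pi_j^0$ is constant on the cosets of $H_j$, and it differs from the group projection by a measure-preserving shear. Theorem 1 gives (3). ∎

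*Proof of Corollary 2.* Adding $t$ to the weights on $V$ and $2t$ to the weight on $Z=\mathbb R$ preserves admissibility. It changes $\Delta(w)$ by $t(Q-\sum c_jQ_j)$. Thus the scaling relation is necessary, and under it we may assume that $Z$ has weight zero.

Put $U_s=\operatorname{span}\{v_a:w(v_a)\ge s\}$. Admissibility means that $\beta(U_s,U_{-s})=0$ for almost every $s>0$. Choosing bases of maximal weight greedily gives
$$\Delta(w)=\int_0^\infty\big(\varphi(U_s)+\varphi(U_{-s})-\varphi(V)\big)\,ds.$$
This proves sufficiency. For necessity, use the weights $1,0,-1$ on a basis adapted to $U\subset U'\subset V$.

In [HS], $V=\mathbb R^n\times\mathbb R^n$, every $p_j$ is block diagonal, and $Z_j=0$. Their conditions (A) and (C1) say that
$$\varphi(\mathbb R^n\times0)=\varphi(0\times\mathbb R^n)=\sigma,\qquad\varphi(X\times0)+\varphi(0\times Y)\le\sigma\quad\text{for }X\perp Y.$$
The first of these gives the scaling relation.

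For $U\subset V$, let $X_U$ be its intersection with the first factor and $Y_U$ its projection to the second. Since each $p_j$ is block diagonal, $\varphi(U)\le\varphi(X_U\times0)+\varphi(0\times Y_U)$. If $\beta(U,U')=0$, then $X_U\perp Y_{U'}$ and $X_{U'}\perp Y_U$. Therefore $\varphi(U)+\varphi(U')\le2\sigma=\varphi(V)$. ∎

## 6. Loomis–Whitney inequalities in every step

*Proof of Theorem 4.* Constants may now depend on $G$ and the $X_j$. Let $\mathfrak g$ be the Lie algebra and $n=\dim\mathfrak g$.

For $\alpha\in(0,\infty)^m$, put $Y_j=\alpha_jX_j$. Let $B(\alpha)\subset\mathfrak g$ be the symmetric convex hull of the $Y_j$ and all their iterated brackets. Then
$$|B(\alpha)|\approx\max_{b\in\mathcal P}\alpha^b,\qquad[B(\alpha),B(\alpha)]\subset B(\alpha),$$
and $\sum b_j=Q$ for every $b\in\mathcal P$.

**Necessity.** Let $W=\exp B(\alpha)$. The Baker–Campbell–Hausdorff formula gives $W\exp([0,1]Y_j)\subset\exp(CB(\alpha))$, so $|\pi_jW|\lesssim|W|/\alpha_j$. Thus (1) implies $\alpha^c\lesssim|B(\alpha)|^{|c|-1}$ for all $\alpha$. Taking all $\alpha_j$ equal gives $|c|-1=1/(Q-1)$. Separation by a hyperplane then gives $(Q-1)c\in\mathcal P$.

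**A Jacobian bound.** Let $J_{\mathbf j}(t)$ be the Jacobian of $t\mapsto\exp(t_1Y_{j_1})\cdots\exp(t_nY_{j_n})$. We claim that

$$\max_{\mathbf j}\ \max_{t\in[-1,1]^n}|J_{\mathbf j}(t)|\gtrsim|B(\alpha)|. \tag{16}$$

For any generating family in a nilpotent Lie algebra, some $J_{\mathbf j}$ is not identically zero, by the usual proof of Chow's theorem. Indeed, suppose a product with fewer than $n$ factors is an embedding on an open set. Some generator must fail to be tangent to its image, since otherwise all brackets would be tangent. We append that generator and continue.

Now normalize the John ellipsoid of $B(\alpha)$ to be the unit ball. The structure constants and generators are then bounded, and some $n$ iterated brackets have determinant bounded below. The nilpotent Lie algebras with generators satisfying these bounds form a compact family. This proves (16).

**Sufficiency.** Let $b=(Q-1)c\in\mathcal P$. Discard the $X_j$ with $b_j=0$. The remaining vectors still span the first layer, and $b$ lies in their polytope.

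Take probability densities $f_j\in C_c$ and a compact set $K$. Put $f_0=I^{-1}1_K\prod(f_j\circ\pi_j)^{c_j}$, where $I>0$ normalizes the integral. In exponential coordinates the $\pi_j$ are polynomial. Apply Proposition 5 to the left-invariant distributions $T^i$ spanned by the first $i$ layers, and translate the resulting point to the identity. Write $\mathcal A_j=[-a_j,a_j]X_j$.

Replace $\Lambda$ by the John ellipsoid of the product of its graded pieces $(\Lambda\cap T^i)\bmod T^{i-1}$. Do the same for $E_j\subset\mathfrak g/\mathbb RX_j$. By (4), volumes change by bounded factors. The quotient map $\Pi_j:\mathfrak g\to\mathfrak g/\mathbb RX_j$ sends $\Lambda$ into $CE_j$. By (6), $\operatorname{ad}(a_jX_j)$ has bounded norm with respect to $E_j$.

Choose $\alpha_j=\min(a_j,|\Lambda|/|E_j|)$. By (5), $\alpha_j\gtrsim f_j/(u_0u_jf_0)$. Extend the ellipsoid norms to exterior powers. For any multivector $\omega$ and $|t|\le1$,

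$$\begin{aligned}\|Y_j\wedge e^{-t\operatorname{ad}Y_j}\omega\|_\Lambda&=\alpha_j\|X_j\|_\Lambda\,\|\Pi_je^{-t\operatorname{ad}Y_j}\omega\|_{\Pi_j\Lambda}\\&\lesssim\alpha_j\|X_j\|_\Lambda\frac{|E_j|}{|\Pi_j\Lambda|}\,\|\Pi_j\omega\|_{E_j}\lesssim\|\omega\|_\Lambda.\end{aligned}$$

The last step uses $|\Pi_j\Lambda|\approx\|X_j\|_\Lambda|\Lambda|$.

Starting from $\omega=1$ and applying this $n$ times gives $|J_{\mathbf j}(t)|\lesssim|\Lambda|$. By (16), $\alpha^b\lesssim|\Lambda|\lesssim1/f_0$. Substituting the lower bounds for the $\alpha_j$ and taking the $(Q-1)$-th root yields
$$I=\frac{\prod f_j^{c_j}}{f_0}\lesssim u_0^{|c|}\prod u_j^{c_j}\lesssim1.$$
The bound is independent of $K$, so (1) follows. ∎
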